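\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On comparison theorems for Markov processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the expected cover time of a Markov chain is a monotone function of its expected hitting times. This analogue of the Gaussian comparison theorems holds with constant one and without reversibility, and comes from an exact minimax formula. A distributional version yields tightness of the cover time of the two-dimensional discrete torus. We also prove a majorizing measure theorem for the local times of nonsymmetric Markov processes, which gives a necessary and sufficient condition for their continuity.
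\end{abstract}

\subjclass[2020]{60E15; 60J10; 60J55; 60G17}

\maketitle
\raggedbottom

\section{Introduction}

Let $V$ be a set of at least two states of a finite irreducible Markov chain, in discrete or continuous time. Write $T_y$ for the first time $t\ge0$ at which the chain is at $y$, and let
$$
H(x,y)=\E_x[T_y],\qquad \tau_V=\max_{y\in V}T_y
$$
be the expected hitting times and the cover time. Our main result is that an inequality between hitting times, which involves only two states at once, passes to the cover time without any loss.

\begin{thm}
\label{thm:main}
Consider any two finite irreducible Markov chains whose state spaces contain $V$. If $H'(x,y)\le H(x,y)$ for all $x,y\in V$, then
$$
\E_o[\tau'_V]\le \E_o[\tau_V]\qquad\text{for every }o\in V.
$$
\end{thm}

When one of the chains is a walk on the complete graph, Theorem \ref{thm:main} reduces to the classical upper and lower bounds of Matthews \cite{Mat88}. For \emph{reversible} chains, a comparison up to a universal constant follows from the theorem of Ding, Lee and Peres \cite{DLP12}, which passes through a Gaussian process. To our knowledge, the exact inequality is new even for reversible chains, and no comparison with a universal constant was known for general chains.

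\subsection{Random processes}

Talagrand's subgaussian comparison theorem \cite{Tal87} bounds the supremum of an arbitrary process once its increments are dominated by those of a Gaussian process. Van Handel \cite{vH25}, building on work of Liu \cite{Liu25}, obtained a stronger form of it from a variational formula, without estimating either side geometrically. We take the same point of view, with a Markov chain in the role of the Gaussian process. Here too the dominated process can be arbitrary.

\begin{defn}
Let $\alpha,\beta$ be two orderings of $V\setminus\{o\}$. A point $z$ is a \emph{record} if no point precedes $z$ in $\beta$ and follows $z$ in $\alpha$. The records appear in the same order $z_1,\ldots,z_s$ in both orderings, and we set
$$
\ell(\alpha,\beta)=H(o,z_1)+H(z_1,z_2)+\cdots+H(z_{s-1},z_s).
$$
\end{defn}

One may think of $\alpha$ as the order in which the states are visited, and of $\beta$ as a list held by an observer who always waits for the first unvisited state on it. The records are the states that the observer waits for. In particular, $z_1$ is the first entry of $\beta$ and $z_s$ is the last entry of $\alpha$.

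\begin{thm}
\label{thm:process}
For every finite irreducible Markov chain and $o\in V$,
$$
\E_o[\tau_V]=\min_{\beta}\max_\alpha\E[\ell(\alpha,\beta)]
=\max_\alpha\min_\beta\E[\ell(\alpha,\beta)],
$$
where the outer extremum is over random orderings and the inner one is over deterministic orderings. Moreover, let $(T'_x)_{x\in V}$ be any integrable and a.s.\ distinct stopping times of any filtration, with $T'_o=0$. If
$$
\E[T'_y-T'_x\mid\cF_{T'_x}]\le H(x,y)\quad\text{on }\{T'_x<T'_y\}
$$
for all $x,y\in V$, then $\E[\max_xT'_x]\le\E_o[\tau_V]$. The same holds with both inequalities reversed.
\end{thm}

By the strong Markov property, Theorem \ref{thm:main} is the special case in which the $T'_x$ are the hitting times of a second chain.

\subsection{The two-dimensional torus}

As no constant is lost, the comparison principle can transfer very fine information from one process to another. We will prove a version for distributions (Proposition \ref{prop:slepian}), in analogy with Slepian's lemma, and deduce the following.

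\begin{thm}
\label{thm:torus}
Let $\tau_n$ be the cover time of simple random walk on $(\mathbb Z/n\mathbb Z)^2$. Then the sequence
$$
\frac{\tau_n}{\frac2\pi n^2\log n}-\big(2\log n-\log\log n\big),\qquad n\ge3,
$$
is tight.
\end{thm}

The leading term is due to Dembo, Peres, Rosen and Zeitouni \cite{DPRZ04}. The second term is due to Abe \cite{Abe21}, following Belius and Kistler \cite{BK17} in the Brownian case. Tightness has been proved for Brownian motion on the sphere \cite{BRZ20} and for planar domains with wired boundary \cite{LS24}, but as far as we know it has remained open for the torus. We obtain it by comparison with the sphere.

\subsection{Local times}
\label{sec:introlocal}

We finally turn to the majorizing measure theorem itself. For a subset $A$ of a metric space with closed balls $B(x,\varepsilon)$, let
$$
\gamma(A)=\sup_{F\subseteq A\text{ finite}}\ \inf_\mu\ \max_{x\in F}
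\int_0^\infty\sqrt{\log\frac1{\mu(B(x,\varepsilon))}}\,d\varepsilon,
$$
where $\mu$ ranges over probability measures on $F$. Up to a universal constant, this is Talagrand's functional $\gamma_2$.

Let $X$ be a Borel right Markov process, and let $\cK$ be a set of states, each of which is regular for itself. Each $x\in\cK$ has a local time $L^x_t$, which we normalize by $\E_x\int_0^\infty e^{-t}dL_t^x=1$ \cite[Chapter V]{BG68}. We equip $\cK$ with the metric
\begin{equation}
\label{eq:d1}
d(x,y)=\sqrt{1-\psi(x,y)\psi(y,x)},\qquad \psi(x,y)=\E_x[e^{-T_y}].
\end{equation}

\begin{thm}
\label{thm:cont}
Suppose that $(\cK,d)$ is compact. The local times have a jointly continuous version on $\cK\times[0,\infty)$, for every starting point, if and only if
$$
\lim_{\delta\to0}\gamma(B(x,\delta))=0\qquad\text{for every }x\in\cK.
$$
\end{thm}

If $\cK$ is compact in the topology of the state space and $\psi$ is continuous, then $d$ induces that topology on $\cK$. The new part of Theorem \ref{thm:cont} is the necessity of the condition, which was known for L\'evy processes \cite{Bar88} and for symmetric processes \cite{MR92}.

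There is a quantitative counterpart for an irreducible continuous-time chain with finite state space $V$ and stationary law $\pi$. In this setting we put
\begin{equation}
\label{eq:d2}
L_t^x=\frac1{\pi(x)}\int_0^t1_{X_s=x}\,ds,\qquad d(x,y)=\sqrt{H(x,y)+H(y,x)},
\end{equation}
and define the \emph{blanket time} $\tau_{\rm bl}=\inf\{t>0:\max_xL^x_t\le2\min_xL^x_t\}$.

\begin{thm}
\label{thm:blanket}
For every such chain, reversible or not, we have up to universal constants
$$
\max_o\E_o[\tau_{\rm bl}]\asymp\max_o\E_o\Big[\max_xL^x_{\tau_V}\Big]\asymp\gamma(V)^2.
$$
\end{thm}

For reversible chains, $\gamma(V)^2$ is also the order of the cover time \cite{DLP12}. This fails in general: the directed $n$-cycle has expected cover time $n-1$, while $d(x,y)^2=n$ for all $x\ne y$ and $\gamma(V)^2\asymp n\log n$. Thus local times are always governed by the metric $d$, but cover times depend on the asymmetry of $H$.

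\subsection{Organization of this paper}

Section \ref{sec:history} discusses earlier work and states the two results from it that we rely on. The comparison principle is proved in section \ref{sec:comparison} and applied to the torus in section \ref{sec:torus}. Section \ref{sec:local}, which is independent of those two sections, treats local times.

\section{On earlier work}
\label{sec:history}

Matthews \cite{Mat88} had the idea of examining the states in a uniformly random order that is independent of the chain. His bounds are sharp when all hitting times are comparable, but do not see structure at several scales. The first half of our argument is his. What we add is that the right random order is generated by the time reversal of the chain being compared with.

Problems with many scales have been approached in two ways. The first is a direct analysis of excursions across nested annuli. Its most precise outcome for a closed surface is the following theorem \cite{BRZ20}, in which Brownian motion has generator $\frac12\Delta$.

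\begin{thm}[Belius--Rosen--Zeitouni]
\label{thm:brz}
Let $\mathcal C_\delta$ be the first time at which Brownian motion on the unit sphere $S^2$ has come within distance $\delta$ of every point. Then
$$
\sqrt{\mathcal C_\delta}-2\sqrt2\,\big(\log\delta^{-1}-\tfrac14\log\log\delta^{-1}\big)
$$
is tight as $\delta\to0$.
\end{thm}

The second way is to use an isomorphism theorem that relates local times to a Gaussian process. This is how Marcus and Rosen \cite{MR92} characterized continuity of local times, and how Ding, Lee and Peres \cite{DLP12} characterized cover times. It requires symmetry.

Without symmetry, the theory of local times has resembled that of Gaussian processes before \cite{Tal87}. Barlow \cite{Bar88} settled the translation-invariant case, as Fernique had done for stationary Gaussian processes. Majorizing measures were shown to be sufficient in great generality by Eisenbaum and Kaspi \cite{EK07} and by Marcus and Rosen \cite{MR13}. Sufficiency rests on the chaining bound, whose usual proof \cite[Chapters 2--3]{Tal21} applies unchanged to processes with values in a normed space.

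\begin{thm}[Fernique; Talagrand]
\label{thm:chain}
Let $(F,d)$ be a finite metric space, and suppose that $\PP[\|Z_x-Z_y\|>s\,d(x,y)]\le Ce^{-cs^2}$ for all $x,y\in F$ and $s\ge0$. Then
$$
\PP\Big[\max_{x,y\in F}\|Z_x-Z_y\|>C'\big(\gamma(F)+s\diam F\big)\Big]\le C'e^{-s^2}
$$
for all $s\ge0$, where $C'$ depends only on $c$ and $C$.
\end{thm}

The work closest to our lower bound is that of Marcus and Rosen \cite{MR17}. They represent permanental processes by conditionally independent gamma variables, and obtain a one-scale minoration in terms of the diagonal of an inverse Green matrix. We use the same mechanism. We control that diagonal by the metric using a trace inequality that goes back to \cite{FJMN85}, which Tetali \cite{Tet99} applied to nonreversible hitting times. The scales are then assembled along a tree, as in \cite{Tal87,DLP12}.

\section{The comparison principle}
\label{sec:comparison}

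\subsection{Two simple lemmas}

Write $U=V\setminus\{o\}$.

\begin{lem}
\label{lem:matthews}
Let $(T'_x)_{x\in U}$ be integrable and a.s.\ distinct stopping times such that $\E[T'_y-T'_x\mid\cF_{T'_x}]\le J(x,y)$ on $\{T'_x<T'_y\}$, for some numbers $J(x,y)$. Let $\alpha$ order $U$ by increasing $T'_x$, and let $\beta$ be deterministic. Then the records satisfy
$$
\E\Big[\max_{x\in U}T'_x\Big]\le\E[T'_{z_1}]+\E\bigg[\sum_{k=2}^sJ(z_{k-1},z_k)\bigg].
$$
The same holds with both inequalities reversed.
\end{lem}

\begin{proof}
Let $E_{xy}$ be the event that $x,y$ are consecutive records. It occurs exactly when $x$ precedes $y$ in $\beta$, $T'_x<T'_y$, and $T'_w\le T'_x$ for every $w$ that precedes $y$ in $\beta$. Hence $E_{xy}\in\cF_{T'_x}$. Now take expectations in the identity
\[
\max_xT'_x=T'_{z_s}=T'_{z_1}+\sum_{x,y}1_{E_{xy}}(T'_y-T'_x).\qedhere
\]
\end{proof}

In particular, if $\alpha_*$ is the order in which the chain started at $o$ visits $U$, then
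\begin{equation}
\label{eq:alpha}
\E[\ell(\alpha_*,\beta)]=\E_o[\tau_V]\qquad\text{for every deterministic }\beta.
\end{equation}
The key point is that the two orderings can exchange roles.

\begin{lem}
\label{lem:dual}
There is a random ordering $\beta_*$ such that $\E[\ell(\alpha,\beta_*)]$ has the same value for every deterministic $\alpha$.
\end{lem}

\begin{proof}
We may work in continuous time, as giving a discrete chain exponential holding times of mean one does not change $H$. Let $\pi$ be the stationary law, $Z(x,y)=\int_0^\infty(P_t(x,y)-\pi(y))\,dt$, and $\varphi(y)=\E_\pi[T_y]$. It is classical \cite[\S2.2]{AF} that
$$
\pi(y)\varphi(y)=Z(y,y),\qquad \pi(y)H(x,y)=Z(y,y)-Z(x,y).
$$
Denote by a hat the corresponding objects for the time-reversed chain. Since $\pi(x)Z(x,y)=\pi(y)\hat Z(y,x)$, we have $\hat\varphi=\varphi$ and
\begin{equation}
\label{eq:reverse}
\hat H(y,x)=H(x,y)+\varphi(x)-\varphi(y).
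\end{equation}

Start the reversed chain from $\pi$, and let $\beta_*$ order $U$ by \emph{decreasing} hitting times $\hat T_x$. Write $\bar\alpha$ for the reverse of an ordering $\alpha$. By definition, the pair $(\bar\beta_*,\bar\alpha)$ has the same records as $(\alpha,\beta_*)$, in the opposite order $z_s,\ldots,z_1$. We apply Lemma \ref{lem:matthews}, with equality, to the times $\hat T_x$ and the deterministic list $\bar\alpha$. Together with \eqref{eq:reverse}, this gives
\begin{align*}
\E\Big[\max_{x\in U}\hat T_x\Big]
&=\varphi(z_s)+\E\bigg[\sum_{k=2}^s\hat H(z_k,z_{k-1})\bigg]\\
&=\E\bigg[\varphi(z_1)+\sum_{k=2}^sH(z_{k-1},z_k)\bigg]
=\E[\ell(\alpha,\beta_*)]+\E[\varphi(z_1)-H(o,z_1)].
\end{align*}
The left-hand side does not depend on $\alpha$. Neither does the last term, because $z_1$ is the first entry of $\beta_*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:process}}

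Take $\alpha_*$ and $\beta_*$ independent. Computing $\E[\ell(\alpha_*,\beta_*)]$ by \eqref{eq:alpha} identifies the common value in Lemma \ref{lem:dual}:
\begin{equation}
\label{eq:beta}
\E[\ell(\alpha,\beta_*)]=\E_o[\tau_V]\qquad\text{for every deterministic }\alpha.
\end{equation}
For any random $\beta$, averaging over an independent $\alpha_*$ gives $\max_\alpha\E[\ell(\alpha,\beta)]\ge\E_o[\tau_V]$, and equality holds for $\beta_*$. This proves the first minimax formula. The second follows in the same way.

Now let $\alpha'$ be the ordering defined by the times $T'_x$. The hypothesis with $x=o$ gives $\E[T'_y]\le H(o,y)$. Thus Lemma \ref{lem:matthews} yields $\E[\max_xT'_x]\le\E[\ell(\alpha',\beta)]$ for every deterministic $\beta$. We average over a copy of $\beta_*$ that is independent of $\alpha'$, and conclude by \eqref{eq:beta}. The reversed inequality is proved identically.\qed

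\subsection{Comparison of distributions}

A \emph{sweep} of a finite set $V$ is a family $(T_x)_{x\in V}$ of stopping times in $[0,\infty]$ whose finite values are a.s.\ distinct. Its \emph{range} is $R=\{x:T_x<\infty\}$, and its \emph{miss probabilities} are
$$
m(x,y)=\PP[T_y=\infty\mid\cF_{T_x}],\quad\text{defined on }\{T_x<T_y\}.
$$
A sweep is \emph{Markov} if it consists of the hitting times of a finite Markov chain that is a.s.\ killed, with any initial law. In that case we take $m(x,y)=\PP_x[T_y=\infty]$.

\begin{prop}
\label{prop:slepian}
Consider two sweeps of $V$, at least one of which is Markov, and let $\lambda,\lambda'\ge0$. Suppose that for all $x\ne y$
$$
\lambda\,\PP[y\in R]\ge\lambda'\,\PP[y\in R'],\qquad m(x,y)\le m'(x,y)\quad\text{a.s.}
$$
Then a $\mathrm{Poisson}(\lambda)$ number of independent copies of $R$ is at least as likely to cover $V$ as a $\mathrm{Poisson}(\lambda')$ number of independent copies of $R'$.
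\end{prop}

\begin{proof}
Suppose first that the second sweep is Markov, and let $h=1-m'$. For $y\in U\subseteq V$, let $w_U(y)$ be the probability that its chain, started at $y$, visits all of $U\setminus\{y\}$ after its last visit to $y$. We decompose according to the point of $U$ whose last visit comes first, and use the Markov property at the first visit to that point. This gives
\begin{equation}
\label{eq:last}
\PP[U\subseteq R']=\sum_{y\in U}w_U(y)\,\PP[y\in R']
\end{equation}
for every initial law. If the chain starts at $x\in U$ and $|U|\ge2$, it covers $U$ exactly when it covers $U\setminus\{x\}$. Hence
\begin{equation}
\label{eq:w}
w_U(x)=\sum_{y\in U\setminus\{x\}}\big(w_{U\setminus\{x\}}(y)-w_U(y)\big)\,h(x,y).
\end{equation}
The differences in this sum are nonnegative by the definition of $w$.

Now consider the first sweep, and let $T_U=\min_{x\in U}T_x$. We claim that for every nonempty $U$ and every stopping time $S$,
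\begin{equation}
\label{eq:claim}
\PP[U\subseteq R\mid\cF_S]\ge\sum_{y\in U}w_U(y)\,\PP[y\in R\mid\cF_S]\quad\text{on }\{S\le T_U\}.
\end{equation}
This is an equality when $|U|=1$, and we proceed by induction. By the tower property it suffices to take $S=T_U$. Both sides vanish on $\{T_U=\infty\}$. On $\{T_U=T_x<\infty\}$, the numbers $p(y)=\PP[y\in R\mid\cF_S]$ satisfy $p(x)=1$ and $p(y)\ge h(x,y)$ for $y\in U\setminus\{x\}$. The induction hypothesis and \eqref{eq:w} therefore give
$$
\PP[U\subseteq R\mid\cF_S]\ge\sum_{y\in U\setminus\{x\}}w_{U\setminus\{x\}}(y)p(y)
\ge w_U(x)+\sum_{y\in U\setminus\{x\}}w_U(y)p(y),
$$
which proves the claim.

Taking $S=0$ and using \eqref{eq:last}, we obtain
\begin{equation}
\label{eq:sets}
\lambda\,\PP[U\subseteq R]\ge\lambda'\,\PP[U\subseteq R']\qquad\text{for every }U\ne\varnothing.
\end{equation}
If instead the first sweep is Markov, we define $w$ from its chain. The same induction proves \eqref{eq:claim} for $R'$ with the inequality reversed, and \eqref{eq:sets} follows again.

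Finally, let $U_s$ be the set left uncovered by a $\mathrm{Poisson}(s\lambda)$ number of copies of $R$ together with a $\mathrm{Poisson}((1-s)\lambda')$ number of copies of $R'$, all independent. Differentiating the Poisson weights yields
$$
\frac{d}{ds}\PP[U_s=\varnothing]=\sum_{U\ne\varnothing}\PP[U_s=U]\,\big(\lambda\PP[U\subseteq R]-\lambda'\PP[U\subseteq R']\big)\ge0.
$$
It remains to compare $s=0$ with $s=1$.
\end{proof}

\section{Proof of Theorem \ref{thm:torus}}
\label{sec:torus}

We will cut both the walk on the torus and Brownian motion on the sphere into independent sweeps. Neither sweep is Markov, so we compare each with a third one that is.

\subsection{Logarithmic sweeps}

Let $\rho$ be a metric on $V$. We say that a sweep is \emph{$A$-logarithmic at scale $n$}, with duration $M\in[A^{-1},A]$, if a.s.\ for all $x\ne y$
\begin{equation}
\label{eq:log}
\bigg|\frac{M}{\PP[y\in R]}-\log n\bigg|\le A,\qquad
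\big|m(x,y)\log n-\log\rho(x,y)\big|\le A.
\end{equation}
We write $\Theta=MN$, where $N$ is the number of independent copies of $R$ that are needed to cover $V$.

\begin{lem}
\label{lem:log}
For all $A,K\ge1$ and $\varepsilon>0$ there is $z$ such that the following holds for large $n$. Consider $A$-logarithmic sweeps of $(V,\rho)$ and $(V',\rho')$ at scales $n$ and $n'\in[n,Kn]$, one of which is Markov. Suppose there is a map $\iota:V\to V'$ with $\rho'(\iota x,\iota y)\ge e^{2A}\rho(x,y)$. Then
$$
\PP[\Theta>t+z\log n]\le\PP[\Theta'>t]+\varepsilon\qquad\text{for }0\le t\le3\log^2n.
$$
\end{lem}

\begin{proof}
Identify $V$ with its image and restrict the second sweep to it, which can only decrease $\Theta'$. Write $L=\log n$ and $g=1+2A\log K$.

Run independent copies of the first sweep one after another, stopping after each with probability $1/g$. This defines a new sweep, which is Markov if the first one is. With $p=\PP[y\in R]$, summing a geometric series shows that its range and miss probabilities satisfy
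$$
\PP[y\in\bar R]=\frac{gp}{1+(g-1)p},\qquad \bar m(x,y)=\frac{m(x,y)}{1+(g-1)p}.
$$
For large $n$ we have $p\ge1/(2AL)$, so that $1+(g-1)p\ge\log n'/\log n$. Therefore
$$
\bar m(x,y)\le\frac{\log\rho(x,y)+A}{\log n'}\le\frac{\log\rho'(x,y)-A}{\log n'}\le m'(x,y).
$$
Moreover, $\PP[y\in\bar R]/(gM)$ and $\PP[y\in R']/M'$ both equal $L^{-1}(1+O(L^{-1}))$, with constants depending only on $A,K$. As $t\le3L^2$, Proposition \ref{prop:slepian} applies to $\bar R,R'$ with
$$
\lambda=\frac{t+\frac23zL}{gM},\qquad\lambda'=\frac{t+\frac13zL}{M'},
$$
provided that $z$ and then $n$ are large.

Let $Q$ and $Q'$ be the total numbers of copies of $R$ and $R'$ used in the two Poisson samples. Then $MQ$ and $M'Q'$ have means $t+\frac23zL$ and $t+\frac13zL$, and variances $O(L^2)$ once $L\ge z$. By Chebyshev's inequality, each of the events $MQ\le t+zL$ and $M'Q'\ge t$ fails with probability $O(z^{-2})$. Hence $\PP[\Theta'\le t]\le\PP[\Theta\le t+zL]+O(z^{-2})$.
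\end{proof}

\subsection{Three sweeps}

On the torus, let $\rho$ be the Euclidean distance, and measure time in units of $\frac2\pi n^2$ steps. The continuous-time walk then has eigenvalues
$$
\mu_k=\tfrac{n^2}\pi\big(2-\cos\tfrac{2\pi k_1}n-\cos\tfrac{2\pi k_2}n\big)\asymp|k|^2,
\qquad k\in(-\tfrac n2,\tfrac n2]^2\cap\mathbb Z^2,
$$
and $\mu_k^{-1}=(2\pi|k|^2)^{-1}+O(n^{-2})$ for $k\neq0$. With $e_k=\cos(2\pi k\cdot(x-y)/n)$, we have the standard estimates
\begin{equation}
\label{eq:fourier}
H(x,y)=\sum_{k\ne0}\frac{1-e_k}{\mu_k}=\log\rho(x,y)+O(1),\qquad\sum_{k\ne0}\frac1{\mu_k}=\log n+O(1)
\end{equation}
for $x\ne y$. The discrete-time walk has the same expected hitting times.

Our Markov sweep is the continuous-time walk started from the uniform law and killed at rate one. Its Green function relative to the uniform law is $G(x,y)=\sum_ke_k/(1+\mu_k)$, and
$$
\PP[y\in R]=\frac1{G(y,y)},\qquad m(x,y)=\frac{G(y,y)-G(x,y)}{G(y,y)}.
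$$
As $\sum_{k\ne0}\mu_k^{-2}=O(1)$, it follows from \eqref{eq:fourier} that \eqref{eq:log} holds with $M=1$.

The other two sweeps are constructed together. Let $X$ be either simple random walk on the torus, with $\dist=\rho/n$, or Brownian motion on $S^2$, with time measured in units of $4$. Fix a small $\varepsilon>0$. From now on, constants may depend on $\varepsilon$ but not on $n$. Choose concentric discs $D_1,D_2,D_3$ of radii $r,2r,3r$, with $r$ independent of $n$, such that $D_3$ occupies at most a fraction $\varepsilon$ of the space for large $n$.

On the torus, $V$ consists of the sites outside $D_3$, and $T_y$ is the hitting time of $y$. On the sphere, $V$ is a maximal $\frac3n$-separated subset of the complement of $D_3$, the metric is $\rho=n\dist$, and $T_y$ is the hitting time of the closed ball of radius $\frac1n$ about $y$. We call these sites or balls the \emph{targets}. In both cases
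\begin{equation}
\label{eq:hit}
\E_\xi[T_y]=\log(n\dist(\xi,y))+O(1)\qquad\text{if }n\dist(\xi,y)\ge1.
\end{equation}
For the torus this is \eqref{eq:fourier}. For the sphere, solving the radial Poisson equation gives $\E_\xi[T_y]=\log\sin(\frac12\dist(\xi,y))-\log\sin\frac1{2n}$.

Call \emph{crossing} the part of the path from an entrance into $D_1$ to the next exit from $D_2$. A crossing meets no target. By Harnack's inequality, the law $\nu_\xi$ of the endpoint of a crossing that starts at $\xi$ satisfies $\nu_\xi\ge c\nu$, where $\nu$ is the exit law from the center and $c>0$. At the end of each crossing, we declare it \emph{successful} with probability $c\,d\nu/d\nu_\xi$, evaluated at the endpoint, and add this decision to the filtration. Given the past up to the start of a crossing, it is successful with probability $c$, and in that case its endpoint has law $\nu$.

Start $X$ from $\nu$, and let $S_1<S_2<\cdots$ be the ends of the successful crossings, with $S_0=0$. The path after $S_i$ is independent of everything that precedes the $i$th successful crossing. Thus the sets of targets met in the intervals $[S_{i-1},S_i]$ are i.i.d., and the lengths of these intervals are identically distributed and $1$-dependent. The times needed to reach $D_1$ and to leave $D_2$ have uniformly bounded second moments, and a crossing has mean length bounded below. Consequently
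\begin{equation}
\label{eq:clock}
M:=\E[S_1]\asymp1,\qquad\E[S_k]=kM,\qquad\mathrm{Var}(S_k)=O(k),
\end{equation}
and the conditional expectation of the time from any visit to a target until the next success is $O(1)$.

Our sweep consists of the times $T_y$, replaced by $\infty$ when $T_y>S_1$. To check \eqref{eq:log}, we use
$$
T_y=S_1-(S_1-T_y)_++(T_y-S_1)_+,
$$
and note that $\E_\nu[T_y]=\log n+O(1)$ by \eqref{eq:hit}. Taking expectations, with $p=\PP[y\in R]$, gives
$$
\E_\nu[T_y]=M-O(p)+(1-p)\,\E_\nu[T_y],
$$
that is, $M/p=\log n+O(1)$. Next subtract $T_x$ and condition on $\cF_{T_x}$. On $\{T_x<T_y\wedge S_1\}$ we obtain
$$
\log\rho(x,y)+O(1)=O(1)+m(x,y)\,\E_\nu[T_y].
$$
All three sweeps are therefore $A$-logarithmic at scale $n$, with $A$ independent of $n$.

\subsection{Conclusion of the proof}

We first construct the maps $\iota$. There is $c>0$ such that each of our three spaces at scale $n$ maps into the grid $\{1,\ldots,\lceil n/c\rceil\}^2$, and the grid $\{1,\ldots,\lfloor cn\rfloor\}^2$ maps into each of them, with all distances multiplied by at least $c$. For the first map, cut the torus open, or project $S^2\setminus D_3$ stereographically, rescale and round. For the second, use a small square away from $D_3$; on the sphere, give the grid a spacing that is a large multiple of $\frac1n$ and move each point to the nearest point of $V$. We compose these maps with an integer dilation of the grid. This shows that for some integer $K$, a map as in Lemma \ref{lem:log} exists from any of the spaces at scale $n$ to any of them at a scale $n'\ge Kn$.

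Write $\xi_n\preceq\eta_n$ if there is $z$ such that
$$
\limsup_{n\to\infty}\big(\PP[\xi_n>t_n+z\log n]-\PP[\eta_n>t_n]\big)\le\varepsilon
$$
for every sequence $t_n\sim2\log^2n$. Let $\Lambda_n=\tau_n/(\frac2\pi n^2)$ and $\Gamma_n=\mathcal C_{1/n}/4$. By symmetry, their laws do not depend on the starting point. Let $\Lambda^\circ_n$ and $\Gamma_n^\circ$ be the times needed to meet all targets when starting from $\nu$. Clearly $\Lambda_n^\circ\le\Lambda_n$ and $\Gamma_n^\circ\le\Gamma_n$.

Conversely, $\Lambda_n\preceq\Lambda_n^\circ$ and $\Gamma_{n/4}\preceq\Gamma_n^\circ$. To see this, start from the uniform law, and note that the first success occurs after a time of bounded mean. Once all targets have been met, the uncovered set lies in $D_3$; on the sphere, this is the set of points at distance more than $\frac4n$ from the path. But at any fixed time, the law of the uncovered set is invariant under translations or rotations. The probability that it is nonempty and contained in $D_3$ is therefore at most $\varepsilon$.

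Finally, the time needed to meet all targets lies between $S_{N-1}$ and $S_N$. By \eqref{eq:clock} and Chebyshev's inequality, it is related to $\Theta=MN$ by $\preceq$ in both directions. With $k=\lfloor n/K^2\rfloor$, Lemma \ref{lem:log} now yields
\begin{gather*}
\Lambda_n\preceq\Lambda^\circ_n\preceq\Theta^{\rm torus}_n\preceq\Theta^{\rm Markov}_{Kn}\preceq\Theta^{\rm sphere}_{K^2n}\preceq\Gamma^\circ_{K^2n}\le\Gamma_{K^2n},\\
\Gamma_{k/4}\preceq\Gamma^\circ_k\preceq\Theta^{\rm sphere}_k\preceq\Theta^{\rm Markov}_{Kk}\preceq\Theta^{\rm torus}_{n}\preceq\Lambda_n^\circ\le\Lambda_n.
\end{gather*}
Let $a_n=2\log^2n-\log n\log\log n$. Theorem \ref{thm:brz} states that $(\Gamma_n-a_n)/\log n$ is tight, and multiplying $n$ by a constant changes $a_n$ by $O(\log n)$. Each line above contains five relations $\preceq$, so for some $z$
$$
\limsup_{n\to\infty}\PP\big[|\Lambda_n-a_n|>z\log n\big]\le11\varepsilon.
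$$
As $\varepsilon$ was arbitrary, the proof is complete.\qed

\section{Proof of Theorems \ref{thm:cont} and \ref{thm:blanket}}
\label{sec:local}

We treat the two settings together. In setting \eqref{eq:d1}, we kill the process at an independent exponential time $\zeta$ of mean one, so that $L^x_t$ now stands for $L^x_{t\wedge\zeta}$. The constants $c,C>0$ are universal, and the initial law is arbitrary.

Given a finite set $W$, the time change by $\sum_{x\in W}L^x$ turns the process into a Markov chain on $W$ whose occupation times are the $L^x$. We call it the \emph{trace} on $W$, and denote by $q_W(x)$ its total rate of leaving $x$. In both settings
\begin{equation}
\label{eq:two}
q_{\{x,y\}}(x)=q_{\{x,y\}}(y)=d(x,y)^{-2}.
\end{equation}
In setting \eqref{eq:d1} this follows by inverting the Green matrix $(\psi(x,y))_{x,y\in W}$ of the trace. In setting \eqref{eq:d2} it is the commute time identity \cite[\S2.2]{AF}.

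\subsection{Estimates at one scale}

Our first estimate is of a well known type; compare \cite{Bar88,EK07}.

\begin{lem}
\label{lem:incr}
For all $b>0$ and $s\ge0$,
$$
\PP\Big[\sup_t|L^x_t\wedge b-L^y_t\wedge b|>s\sqrt b\,d(x,y)\Big]\le Ce^{-cs^2}.
$$
\end{lem}

\begin{proof}
Let $D=d(x,y)^2$. By \eqref{eq:two}, the trace on $\{x,y\}$ alternates between the two states at rate $1/D$ until it is killed. Removing the killing can only increase the supremum. Let $\sigma=1$ at $x$ and $\sigma=-1$ at $y$. Then $L^x-L^y+D\sigma/2$ is a martingale with jumps of size $D$ at rate $1/D$. One of the local times has reached $b$ by time $2b$ of the trace, and after that the truncated difference cannot increase in absolute value.

By Bernstein's inequality for martingales, the supremum exceeds $D+a$ with probability at most $2\exp(-a^2/(4bD+aD))$. As the supremum is at most $b$, we may assume $2<s<\sqrt{b/D}$. It then suffices to take $a=s\sqrt{bD}/2$.
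\end{proof}

The next lemma takes the place of symmetry. It says that at most points of a separated set, the trace has long holding times.

\begin{lem}
\label{lem:foster}
If $|W|\ge2$ and $d(x,y)\ge\delta$ for all distinct $x,y\in W$, then
$$
\sum_{x\in W}q_W(x)\le\frac{2|W|}{\delta^2}.
$$
\end{lem}

\begin{proof}
Let $-A$ be the generator of any a.s.\ killed chain on $W$, with Green matrix $u=A^{-1}$. We claim that
\begin{equation}
\label{eq:foster}
u_{xy}u_{yx}\le(1-r)u_{xx}u_{yy}\ \text{ for all }x\ne y
\quad\Longrightarrow\quad r\sum_xA_{xx}u_{xx}\le2|W|.
\end{equation}
Both statements are unchanged if $A$ is multiplied on either side by a positive diagonal matrix. Replacing $A$ by $\mathrm{diag}(u^\top1)\,A\,\mathrm{diag}(u1)$, we may assume that its row and column sums are positive. Then $A+A^\top$ is diagonally dominant, hence positive definite. Moreover, $u$ and $u^\top$ are both Green matrices, so $u_{xy}\le u_{xx}\wedge u_{yy}$.

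If $A^\top v=\theta Av$ for a complex vector $v\ne0$, then $\overline{v^*Av}=\theta\,v^*Av$ with $v^*Av\ne0$. Thus all eigenvalues of $uA^\top$ have modulus one, and
$$
\sum_{x,y}A_{xy}(u_{xy}+u_{yx})=\mathrm{tr}(uA^\top)+\mathrm{tr}(uA)\le2|W|.
$$
Let $s_x=\sqrt{u_{xx}}$. As $a+a'\le1+aa'$ for $a,a'\in[0,1]$, we have $u_{xy}+u_{yx}\le(2-r)s_xs_y$ for $x\ne y$. The off-diagonal entries of $A$ are nonpositive, so the left-hand side above is at least
$$
r\sum_xA_{xx}u_{xx}+(2-r)\,s^\top As\ge r\sum_xA_{xx}u_{xx}.
$$
This proves \eqref{eq:foster}, which is the desired conclusion in setting \eqref{eq:d1}.

In setting \eqref{eq:d2}, kill the chain at rate $\lambda$, apply \eqref{eq:foster} to its trace, and let $\lambda\to0$. Then $A_{xx}\to q_W(x)$ and $\lambda u_{xx}\to1$. The quantity $u_{xx}-u_{xy}u_{yx}/u_{yy}$ is the mean holding time at $x$ of the trace on $\{x,y\}$, and so converges to $d(x,y)^2$. We may therefore take $r=\lambda(\delta^2-o(1))$.
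\end{proof}

We deduce a Sudakov minoration that holds with high probability. Let $\theta_z(b)$ be the first time at which $L^z$ reaches $b$.

\begin{lem}
\label{lem:sudakov}
Let $W$ consist of $N\ge2$ points with mutual distances in $[\delta,12\delta]$, and let $\kappa=\frac1{10}\delta\sqrt{\log N}$. For $z\in W$, $b>0$ and $\theta=\theta_z(b)$,
$$
\PP\Big[\theta<\infty,\ \max_{w\in W}\sqrt{L^w_\theta}<\sqrt b+\kappa\Big]\le Ce^{-c\min(\log N,\,b/\delta^2)}.
$$
In setting \eqref{eq:d2} we also have $\PP[\max_{w\in W}L^w_{\tau_W}<\kappa^2]\le CN^{-c}$.
\end{lem}

\begin{proof}
We may assume $N\ge4$. By Lemma \ref{lem:foster}, the set $W'$ of points $w\ne z$ with $q_W(w)\le4/\delta^2$ has at least $N/4$ elements.

Condition on the sequence of states visited by the trace on $W$, and on its holding times at $z$. This determines whether $\theta<\infty$ and, in that case, the number $n_w$ of visits to each $w\in W'$ before $\theta$. The variables $q_W(w)L^w_\theta$ are then conditionally independent and distributed as $\xi_{n_w}$, where $\xi_n$ is a sum of $n$ independent standard exponentials. We will use that
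\begin{equation}
\label{eq:gamma}
\PP[\xi_n\le n]\ge\tfrac12,\qquad\PP\big[\sqrt{\xi_n}\ge\sqrt n+s\big]\ge ce^{-3s^2}\quad(n\ge1,\ s\ge0).
\end{equation}
The first bound is classical, and is trivial for $n=0$. For the second, let $f$ be the density of $\sqrt{\xi_n}$. Then $f(\sqrt n)\ge2/e$ by Stirling's formula, $(\log f)'(\sqrt n)\ge-1$, and $(\log f)''\ge-4$ on $[\sqrt n,\infty)$.

Let $h=\min(\log N,b/\delta^2)$ and $b'=(\sqrt b-\frac1{10}\delta\sqrt h)^2>0$. Call $w\in W'$ \emph{bad} if $\theta<\infty$ and $n_w<b'q_W(w)$. Since $b-b'\ge\frac1{10}\delta\sqrt{bh}$, the first bound in \eqref{eq:gamma} and Lemma \ref{lem:incr} give
$$
\PP[w\text{ is bad}]\le2\,\PP[\theta<\infty,\ L^w_\theta<b']\le Ce^{-ch}.
$$
By Markov's inequality, at most half of $W'$ is bad, except with probability $Ce^{-ch}$. Suppose that $\theta<\infty$ and $w$ is not bad. By \eqref{eq:gamma} with $s=\frac25\sqrt{\log N}$, we then have
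$$
\sqrt{L^w_\theta}\ge\sqrt{b'}+\tfrac15\delta\sqrt{\log N}\ge\sqrt b+\kappa
$$
with conditional probability at least $cN^{-1/2}$. The probability that $N/8$ such independent events all fail is at most $e^{-c\sqrt N}$. This proves the first assertion.

For the second, the first holding times of the trace at the points of $W'$ are independent, and each exceeds $\kappa^2$ with probability at least $N^{-1/25}$. At least two of them do so, except with probability $CN^{-c}$. At most one of them is incomplete at time $\tau_W$.
\end{proof}

\subsection{Combining the scales}

The following is a variant of Talagrand's description of $\gamma$ by trees \cite[Chapter 3]{Tal21}. We include the proof, which is his greedy construction followed by a pruning step.

\begin{lem}
\label{lem:tree}
Let $K\ge1$ and let $F$ be a finite metric space. There is a finite rooted tree with labels $x_v\in F$, in which each inner vertex $v$ has $N_v$ children and a scale $\delta_v$, such that:
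\begin{enumerate}[\rm(i)]
\item The labels of the children of $v$ include $x_v$, and their mutual distances lie in $[\delta_v,12\delta_v]$.
\item Each inner vertex has $\log N_v\ge K$. If $w$ is an inner child of $v$, then $\log N_w\ge K\log N_v$ and $\delta_w\le\delta_v/K$.
\item Along every branch, $\gamma(F)\le C_K(\diam F+\sum_v\delta_v\sqrt{\log N_v})$, where $C_K$ depends only on $K$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $F$ itself attains the supremum in the definition of $\gamma(F)$, and that $\diam F=1$. Let $\varepsilon_j=2^{-j}$, and fix an integer $p$ with $2^p\ge\max(K,16)$. Set $f_j=0$ when $\varepsilon_j$ is less than all nonzero distances. For smaller $j\ge0$, define recursively
$$
f_j(x)=\max_W\Big\{\varepsilon_j\sqrt{\log|W|}+\min_{w\in W}f_{j+p}(w)\Big\},
$$
where $W\subseteq B(x,\varepsilon_j)$ is nonempty with mutual distances greater than $\varepsilon_{j+1}$. Let $f^*=\max_{j,x}f_j(x)$.

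We construct nested partitions, starting from $\{F\}$. Each cell at level $j$ has a center $x$ and lies in $B(x,\varepsilon_j)$. We split it by repeatedly choosing a point $w_l$ that maximizes $f_{j+p}$ over what remains of the cell, and removing what remains in $B(w_l,\varepsilon_{j+1})$ as the $l$th piece, with center $w_l$.

Fix $y\in F$. Let $y_j$ be the center of its cell at level $j$, and let $l_j$ be the index of the piece of that cell that contains $y$. This piece also contains $y_{j+p}$. Taking $W=\{w_1,\ldots,w_{l_j}\}$ therefore gives
$$
\varepsilon_j\sqrt{\log l_j}\le f_j(y_j)-f_{j+p}(y_{j+p}),
\qquad\text{so}\qquad\sum_j\varepsilon_j\sqrt{\log l_j}\le pf^*.
$$
Define $\mu$ by dividing the mass of each cell among its pieces in proportion to $l^{-2}$. Then $\mu(B(y,2\varepsilon_j))\ge\prod_{i<j}(2l_i^2)^{-1}$, and thus $\gamma(F)\le C(1+pf^*)$.

Unfolding the recursion for $f^*$ produces a tree in which $\sum_v\varepsilon_v\sqrt{\log N_v}\ge f^*$ along every branch, where the scale $\varepsilon_v$ decreases by $2^{-p}$ at each step. All points below a child of $v$ are within $\varepsilon_v/15$ of that child. Points below distinct children are therefore at distance in $[\delta_v,12\delta_v]$, with $\delta_v=\varepsilon_v/4$.

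We now prune from the root down. Let $h$ be the value of $\log N$ at the nearest retained ancestor, or $h=1$ if there is none. We retain an inner vertex $v$ if $\log N_v\ge Kh$, and otherwise replace it by one of its children. On any branch, the vertices dropped between a retained vertex $v$ and the next one contribute at most $\sqrt K\varepsilon_v\sqrt{\log N_v}$ in total. Those dropped before the first retained vertex contribute at most $2\sqrt K$. This gives (ii) and (iii). To obtain (i), work from the leaves up and give each inner vertex the label of one of its children.
\end{proof}

\begin{prop}
\label{prop:lower}
Let $F$ be a finite set of diameter $\Delta>0$. There is $z\in F$ such that for all $b\ge C\Delta^2$, with $\theta=\theta_z(b)$,
$$
\PP\Big[\theta<\infty,\ \max_{x\in F}\sqrt{L^x_\theta}<\sqrt b+c\gamma(F)-\Delta\Big]\le\frac1{10}.
$$
In setting \eqref{eq:d2} we also have $\PP[\max_{x\in F}(L^x_{\tau_F})^{1/2}<c\gamma(F)-\Delta]\le\frac1{10}$.
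\end{prop}

\begin{proof}
Take the tree of Lemma \ref{lem:tree} for a large universal $K\ge100$, and let $z$ be the label of its root. If the root is a leaf, both claims are trivial by (iii). Otherwise, assign the level $b\ge K\Delta^2$ to the root, and define the level of each child $w$ of $v$ by
$$
\sqrt{b_w}=\sqrt{b_v}+\tfrac1{10}\delta_v\sqrt{\log N_v}.
$$
We say that an inner vertex $v$ \emph{fails} if $\theta_{x_v}(b_v)$ is finite and no child $w$ has $\theta_{x_w}(b_w)\le\theta_{x_v}(b_v)$. If $\theta<\infty$ and no vertex fails, some leaf $w$ has $L^{x_w}_\theta\ge b_w$. By (iii), $\sqrt{b_w}\ge\sqrt b+c\gamma(F)-\Delta$.

By Lemma \ref{lem:sudakov}, the root fails with probability at most $Ce^{-cK}$. If $w$ is an inner child of $v$, then (ii) shows that both $\log N_w$ and $b_w/\delta_w^2$ are at least $K\log N_v$. Hence $w$ fails with probability at most $CN_v^{-cK}\le CN_v^{-2}$ for large $K$. The total failure probability is thus at most $Ce^{-cK}+C\sum_vN_v^{-1}$, where the sum is over inner vertices.

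The inner children of $v$ contribute at most $N_v^{1-K}\le\frac12N_v^{-1}$ to this sum. The sum is therefore at most $2e^{-K}$, and the first claim follows for large $K$. For the second claim, assign the level $0$ to the root and use the second part of Lemma \ref{lem:sudakov} there. The estimates at the other vertices are unchanged.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:blanket}]
As $t=\sum_x\pi(x)L^x_t$, we have $\min_xL^x_t\le t\le\max_xL^x_t$. Since $\tau_V\le\tau_{\rm bl}$, it follows that
$$
\tau_V\le\max_xL^x_{\tau_V}\le2\tau_{\rm bl}.
$$
Let $\Delta=\diam V$. The middle quantity in the theorem is at least $\max H\ge\Delta^2/2$. By Proposition \ref{prop:lower}, it is also at least $\frac9{10}(c\gamma(V)-\Delta)_+^2$. It is therefore at least $c\gamma(V)^2$.

It remains to bound $\tau_{\rm bl}$ from above. Note that $\Delta\le C\gamma(V)$. By Lemma \ref{lem:incr} and Theorem \ref{thm:chain}, we have $|L^x_t\wedge b-L^y_t\wedge b|\le b/2$ for all $x,y,t$, except with probability $Ce^{-cb/\gamma(V)^2}$. On this event, all local times are at least $b/2$ when the largest one first reaches $b$, which happens by time $b$. Thus $\PP[\tau_{\rm bl}>b]\le Ce^{-cb/\gamma(V)^2}$, and we integrate over $b$.
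\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
Suppose first that there is a jointly continuous version under $\PP_x$. Then
$$
\Omega_\delta=\sup_{t\le\zeta}\ \sup_{y,y'\in B(x,\delta)}\Big|\sqrt{L^y_t}-\sqrt{L^{y'}_t}\Big|
$$
tends to zero a.s.\ as $\delta\to0$. For small $\delta$, we may apply Proposition \ref{prop:lower} with $b=1$ to any finite $F\subseteq B(x,\delta)$ with at least two points. Under $\PP_z$ the total local time at $z$ is a standard exponential, so
$$
\PP_x[\theta_z(1)<\infty]=\frac{\psi(x,z)}e\ge\frac{1-\delta^2}e\ge\frac3{10}.
$$
Hence $\PP_x[\Omega_\delta\ge c\gamma(F)-2\delta]\ge\frac15$ for every such $F$. This forces $\gamma(B(x,\delta))\to0$.

Conversely, suppose that the condition holds, and fix $\eta>0$. By compactness, $\cK$ is covered by a finite number $J$ of open balls on which $\gamma\le\eta$. For small $\delta$, every ball of radius $2\delta$ lies in one of them. Any set that contains $k$ points at mutual distances at least $\delta$ has $\gamma\ge\frac\delta2\sqrt{\log k}$. The size $N$ of a maximal $\delta$-separated subset of $\cK$ therefore satisfies
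$$
\delta\sqrt{\log N}\le\delta\sqrt{\log J}+2\eta.
$$

Let $\cK_0$ be a countable dense subset of $\cK$. Any two points at distance at most $\delta$ lie in a common ball of radius $2\delta$ about one of these $N$ points. Lemma \ref{lem:incr}, Theorem \ref{thm:chain} and a union bound over the balls give
$$
\limsup_{\delta\to0}\ \E\Bigg[\sup_{\substack{x,y\in\cK_0\\ d(x,y)\le\delta}}\sup_t|L^x_t\wedge b-L^y_t\wedge b|\Bigg]\le C\eta\sqrt b.
$$
As $\eta$ is arbitrary, $x\mapsto L^x\wedge b$ is a.s.\ uniformly continuous on $\cK_0$ in the supremum norm, for every integer $b$.

To remove the truncation, note that on each of the $J$ balls the oscillation of $L^x_\zeta\wedge b$ over $\cK_0$ has mean $O(\sqrt b)$, while $L^x_\zeta$ is a.s.\ finite at any fixed point. Letting $b\to\infty$ shows that $\sup_{x\in\cK_0}L^x_\zeta<\infty$ a.s. Thus the local times are a.s.\ uniformly continuous on $\cK_0\times[0,\zeta]$. Since $\zeta$ is independent of $X$ and unbounded, the same holds for the unkilled process on every bounded time interval. By Lemma \ref{lem:incr}, the continuous extension to $\cK$ is a version of the local times.
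\end{proof}

Two questions are left open. The formula of Theorem \ref{thm:process} is exact, but it ranges over exponentially many orderings, and we do not know an efficiently computable functional of $H$ that gives the order of every nonreversible cover time. Also, our comparison with the sphere tolerates bounded errors in the hitting times, so it does not identify a limit law in Theorem \ref{thm:torus}.

\begin{thebibliography}{99}

\bibitem{Abe21} Y.~Abe. Second-order term of cover time for planar simple random walk. \emph{J. Theoret. Probab.} 34, 2021.

\bibitem{AF} D.~Aldous and J.~A. Fill. \emph{Reversible Markov chains and random walks on graphs}. Unfinished monograph, 2002.

\bibitem{Bar88} M.~T. Barlow. Necessary and sufficient conditions for the continuity of local time of L\'evy processes. \emph{Ann. Probab.} 16, 1988.

\bibitem{BK17} D.~Belius and N.~Kistler. The subleading order of two dimensional cover times. \emph{Probab. Theory Related Fields} 167, 2017.

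\bibitem{BRZ20} D.~Belius, J.~Rosen, and O.~Zeitouni. Tightness for the cover time of the two dimensional sphere. \emph{Probab. Theory Related Fields} 176, 2020.

\bibitem{BG68} R.~M. Blumenthal and R.~K. Getoor. \emph{Markov processes and potential theory}. Academic Press, 1968.

\bibitem{DPRZ04} A.~Dembo, Y.~Peres, J.~Rosen, and O.~Zeitouni. Cover times for Brownian motion and random walks in two dimensions. \emph{Ann. of Math.} 160, 2004.

\bibitem{DLP12} J.~Ding, J.~R. Lee, and Y.~Peres. Cover times, blanket times, and majorizing measures. \emph{Ann. of Math.} 175, 2012.

\bibitem{EK07} N.~Eisenbaum and H.~Kaspi. On the continuity of local times of Borel right Markov processes. \emph{Ann. Probab.} 35, 2007.

\bibitem{FJMN85} M.~Fiedler, C.~R. Johnson, T.~L. Markham, and M.~Neumann. A trace inequality for $M$-matrices and the symmetrizability of a real matrix by a positive diagonal matrix. \emph{Linear Algebra Appl.} 71, 1985.

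\bibitem{Liu25} J.~Liu. Simple and sharp generalization bounds via lifting. Preprint, 2025.

\bibitem{LS24} O.~Louidor and S.~Saglietti. Tightness for the cover time of wired planar domains. Preprint, 2024.

\bibitem{MR92} M.~B. Marcus and J.~Rosen. Sample path properties of the local times of strongly symmetric Markov processes via Gaussian processes. \emph{Ann. Probab.} 20, 1992.

\bibitem{MR13} M.~B. Marcus and J.~Rosen. A sufficient condition for the continuity of permanental processes with applications to local times of Markov processes. \emph{Ann. Probab.} 41, 2013.

\bibitem{MR17} M.~B. Marcus and J.~Rosen. Conditions for permanental processes to be unbounded. \emph{Ann. Probab.} 45, 2017.

\bibitem{Mat88} P.~Matthews. Covering problems for Markov chains. \emph{Ann. Probab.} 16, 1988.

\bibitem{Tal87} M.~Talagrand. Regularity of Gaussian processes. \emph{Acta Math.} 159, 1987.

\bibitem{Tal21} M.~Talagrand. \emph{Upper and lower bounds for stochastic processes}. Second edition, Springer, 2021.

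\bibitem{Tet99} P.~Tetali. Design of on-line algorithms using hitting times. \emph{SIAM J. Comput.} 28, 1999.

\bibitem{vH25} R.~van Handel. On the subgaussian comparison theorem. arXiv:2512.18588, 2025.

\end{thebibliography}

\end{document}
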